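\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\me}{\mathrm e}
\newcommand{\md}{\,\mathrm d}
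\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\mean}{\mathbb E}
\DeclareMathOperator{\prob}{\mathbb P}
\DeclareMathOperator{\Mean}{\mathrm E}
\DeclareMathOperator{\Prob}{\mathrm P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[The dynamic RCM under optimal moment conditions]{Quenched invariance principle and local limit theorems for time-dependent ergodic conductances under optimal moment conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Random conductance model, invariance principle, local limit theorem, entropy, De Giorgi iteration}

\begin{abstract}
We prove that the random walk among space-time ergodic conductances on $\bbZ^d$, $d\ge2$, satisfies a quenched invariance principle and a quenched local limit theorem in total variation as soon as the conductances and their reciprocals are integrable. For $d\ge3$ the invariance principle is new even for static conductances. We also identify the moments needed for the local limit theorem in the uniform norm. A positive moment of order $p$ and a negative moment of order $q$ suffice if and only if $(d+2)/p+d/q<2$, and on the critical line an additional logarithmic factor suffices.
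\end{abstract}

\maketitle

\section{Introduction}
Two basic questions about the random conductance model (RCM) are whether the walk converges to Brownian motion in almost every environment, and whether its heat kernel converges to the Gaussian density. For general ergodic environments in dimension $d\ge3$, and for time-dependent ones in dimension $d\ge2$, the known answers require moment conditions that become stronger as $d$ grows. In the time-dependent case the invariance principle is due to Andres, Chiarini, Deuschel and Slowik \cite{ACDS18}, and the local limit theorem to Andres, Chiarini and Slowik \cite{ACS21}.

In this paper we determine which moments are really needed. First moments suffice for the invariance principle and for the local limit theorem in total variation. For uniform convergence of the heat kernel we extend the theorem of \cite{ACS21} to the boundary of its range of exponents, at the price of a logarithm. We also show that without the logarithm it is false on that boundary and beyond it.

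\subsection{Setting and main results}
Let $d\ge2$ and let $E_d$ be the set of nearest neighbour edges of $\bbZ^d$. Let $(\Omega,\mathcal F,\prob)$ be a probability space with a group of transformations $(\tau_{t,x}:(t,x)\in\bbR\times\bbZ^d)$. Each $\om\in\Omega$ determines conductances $\om_t(e)\in(0,\infty)$, which are measurable in $\om$ and satisfy $(\tau_{t,x}\om)_s(e)=\om_{t+s}(e+x)$. The standard example is the space of conductance configurations with its shifts.

\begin{assumption}\label{ass:P}
\begin{enumerate}[(i)]
\item $\prob$ is invariant under all $\tau_{t,x}$, and $\prob[A]\in\{0,1\}$ whenever $\prob[A\triangle\tau_{t,x}A]=0$ for all $(t,x)$.
\item The map $(\om,t,x)\mapsto\tau_{t,x}\om$ is jointly measurable.
\item $\mean[\om_0(e)]<\infty$ and $\mean[\om_0(e)^{-1}]<\infty$ for all $e\in E_d$.
\end{enumerate}
\end{assumption}

This is the standing assumption of \cite{ACDS18,ACS21}, and it includes static ergodic conductances. Under $\Prob^\om_{s,x}$ let $X$ be the variable speed random walk started in $x$ at time $s$, with generator
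\[
\cL^\om_tf(x)=\sum_{y\sim x}\om_t(x,y)\big(f(y)-f(x)\big).
\]
For $\prob$-a.e.\ $\om$ it does not explode \cite[Lemma~4.1]{ACDS18}. We write $p^\om(s,x;t,y):=\Prob^\om_{s,x}[X_t=y]$ for its heat kernel, and $X^{(n)}_t:=n^{-1}X_{n^2t}$.

\begin{theorem}[Quenched invariance principle]\label{thm:ip}
Suppose that Assumption~\ref{ass:P} holds. For $\prob$-a.e.\ $\om$, the process $X^{(n)}$ converges in law under $\Prob^\om_{0,0}$ to a Brownian motion with a deterministic non-degenerate covariance matrix $\Sigma^2$.
\end{theorem}

Let $k_t(x):=((2\pi t)^d\det\Sigma^2)^{-1/2}\exp(-x\cdot(\Sigma^2)^{-1}x/2t)$ be the density of the limit at time $t$.

\begin{theorem}[Quenched local CLT in $\ell^r$]\label{thm:lr}
Suppose that Assumption~\ref{ass:P} holds. Then, for $\prob$-a.e.\ $\om$,
\begin{equation}\label{eq:tv}
\lim_{t\to\infty}\sum_{x\in\bbZ^d}\big|p^\om(0,0;t,x)-k_t(x)\big|=0 .
\end{equation}
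More generally, let $q\in[1,\infty)$ be such that $\mean[\om_0(e)^{-q}]<\infty$ for all $e$. Then, $\prob$-a.s., for every $r\in[1,\infty)$ with $r(d-2q)<d$,
\begin{equation}\label{eq:lr}
\lim_{t\to\infty}t^{\frac d2(1-\frac1r)}\,\big\|p^\om(0,0;t,\cdot)-k_t\big\|_{\ell^r(\bbZ^d)}=0 .
\end{equation}
\end{theorem}

Thus first moments give \eqref{eq:lr} for all $r<d/(d-2)$, and every finite $r$ is allowed once $q\ge d/2$.

For $p,q\in[1,\infty]$ we say that $M(p,q)$ holds if $\om_0(e)\in L^p(\prob)$ and $\om_0(e)^{-1}\in L^q(\prob)$ for all $e$. The main theorem of \cite{ACS21} states that $\prob$-a.s., for all $K>0$ and $0<T_1<T_2$,
\begin{equation}\label{eq:unif}
\lim_{n\to\infty}\sup_{|x|\le K}\sup_{t\in[T_1,T_2]}\big|n^dp^\om(0,0;n^2t,\lfloor nx\rfloor)-k_t(x)\big|=0,
\end{equation}
provided that $M(p,q)$ holds with $\frac1{p-1}+\frac1{(p-1)q}+\frac1q<\frac2d$. This inequality is equivalent to
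\begin{equation}\label{eq:cond}
\frac{d+2}{p}+\frac dq<2 .
\end{equation}
Theorem~\ref{thm:ip} is proved in \cite{ACDS18} under the same condition. By \eqref{eq:tv}, the convergence in \eqref{eq:unif} holds without this condition if, at each time, $o(n^d)$ sites are discarded. The next theorem says when no site needs to be discarded.

\begin{theorem}[Uniform local CLT]\label{thm:unif}
Let $p,q\in[1,\infty]$.
\begin{enumerate}[(i)]
\item Let $\frac{d+2}p+\frac dq\le2$. Suppose that Assumption~\ref{ass:P} holds and that, for all $e$,
\[
\om_0(e)\log^5\!\big(\me+\om_0(e)\big)\in L^p(\prob),\qquad
\om_0(e)^{-1}\log^5\!\big(\me+\om_0(e)^{-1}\big)\in L^q(\prob).
\]
Then $\prob$-a.s.\ \eqref{eq:unif} holds for all $K>0$ and $0<T_1<T_2$.
\item Let $\frac{d+2}p+\frac dq\ge2$. There is an environment satisfying Assumption~\ref{ass:P} and $M(p,q)$ for which \eqref{eq:unif}, with $K=1$ and $[T_1,T_2]=[\frac12,3]$, fails $\prob$-a.s.
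\end{enumerate}
Consequently, $M(p,q)$ implies \eqref{eq:unif} for all environments satisfying Assumption~\ref{ass:P} if and only if \eqref{eq:cond} holds.
\end{theorem}

For the last assertion, note that under \eqref{eq:cond} one can decrease $p$ and $q$ slightly and so absorb the logarithms.

For static conductances, the quenched invariance principle under first moments was proved in $d\le2$ by Biskup \cite{Bi11}. In $d\ge3$ it was obtained under $1/p+1/q<2/d$ in \cite{ADS15}, and under $1/p+1/q<2/(d-1)$ by Bella and Sch\"affner \cite{BS20}. The condition $p=q=1$ has been expected to be the right one in all dimensions, see \cite[Section~3.1]{An25}, and Theorem~\ref{thm:ip} confirms this. The exponent $1$ cannot be lowered, as Barlow, Burdzy and Tim\'ar \cite{BBT16} showed on $\bbZ^2$. For time-dependent conductances, first moments were known to suffice in $d=1$ \cite{Bi19}. Bounded conductances that may vanish are treated in \cite{BR18}; they are not covered here.

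In the static case, \eqref{eq:unif} holds if $1/p+1/q<2/(d-1)$ and $q>d/2$ \cite{BS22}. It is asked in \cite{BS22} to what extent a similar gain is possible for time-dependent conductances. By Theorem~\ref{thm:unif}-(ii) there is none in the range of exponents. In particular, the condition of \cite{ACS21}, described there as non-optimal in view of the static results, is sharp for \eqref{eq:unif} in the class of dynamic environments. Heat kernel upper bounds for degenerate conductances have also been derived from anchored Nash inequalities \cite{MO16,ACSY26}, and an annealed local limit theorem for dynamic conductances bounded from below is proved in \cite{DKS23}.

\begin{remark}
(i) For static conductances $p^\om(0,0;2t,0)=\|p^\om(0,0;t,\cdot)\|_{\ell^2}^2$. Hence \eqref{eq:lr} gives $t^{d/2}p^\om(0,0;t,0)\to k_1(0)$ whenever $q>d/4$. In $d\le3$ this needs first moments only.

(ii) We do not determine the best power of the logarithm in Theorem~\ref{thm:unif}-(i), nor the best range of $r$ in \eqref{eq:lr} when $q<d/2$.
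\end{remark}

\subsection{The method}
The proofs in \cite{ADS15,ACDS18,BS20} bound the corrector uniformly on large boxes, and this is where higher moments enter. We control the law $u_t$ of $X_t$ instead. The main observation is that Nash's differential inequality can be arranged so that the small conductances appear only through
\[
\sum_xu_t(x)\sum_{y\sim x}\om_t(x,y)^{-1}.
\]
This is a quenched expectation of a function of the environment seen from the particle. Its time averages converge almost surely under a first moment, by the ergodic theorem for Markov operators. We obtain the correct decay of $\|u_t\|_{\ell^r}$ for some $r>1$, and then it is enough that the corrector is small on average.

For tightness we combine the entropy argument of Nash \cite{Na58} with a forward-backward martingale decomposition in the spirit of Lyons and Zheng \cite{LZ88}. Nash's argument has been used for quenched limit theorems by Barlow and Deuschel \cite{BD10} and by T\'oth \cite{To18}, in both cases with conductances bounded from below. The entropy bound also controls $\|\nabla u_t\|_{\ell^1}$ at most times, which replaces H\"older regularity in the proof of Theorem~\ref{thm:lr}. Theorem~\ref{thm:unif}-(i) then follows by a De Giorgi iteration like the one in \cite{ACS21}, run at the critical exponents.

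The counterexample uses a mechanism that is absent in static environments. A bump can be carried over a distance much larger than its width if the conductances are large along its level sets and small across them. Its back and its front then exchange mass at nearly equal heights, so little is dissipated. A related effect underlies the water transport problem of \cite{HH19}. The exponents for which this transport is compatible with $M(p,q)$ are exactly those violating \eqref{eq:cond}.

\subsection{Structure of the paper}
Section~\ref{sec:hk} contains the heat kernel bounds and tightness. In Section~\ref{sec:ip} we construct harmonic coordinates and prove Theorem~\ref{thm:ip}. Theorems~\ref{thm:lr} and \ref{thm:unif}-(i) are proved in Section~\ref{sec:lclt}, and Theorem~\ref{thm:unif}-(ii) in Section~\ref{sec:opt}.

\section{Heat kernel bounds and tightness}\label{sec:hk}

\subsection{Setting and notation}
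Assumption~\ref{ass:P} is in force in Sections~\ref{sec:hk}--\ref{sec:lclt}. Let $\cN:=\{\pm e_1,\dots,\pm e_d\}$. For $e=\{x,x+e_i\}$ put $\nabla f(e):=f(x+e_i)-f(x)$, and set
\[
\cE_t(f,g):=\sum_{e}\om_t(e)\nabla f(e)\nabla g(e),\quad
\mu_t(x):=\sum_{y\sim x}\om_t(x,y),\quad
\nu_t(x):=\sum_{y\sim x}\frac1{\om_t(x,y)} .
\]
We abbreviate $\cE_t(f):=\cE_t(f,f)$, $\Prob:=\Prob^\om_{0,0}$ and $u_t:=p^\om(0,0;t,\cdot)$, and we write $\|\cdot\|_r$ for $\ell^r$-norms with respect to the counting measure. Note that $u_t>0$ for $t>0$. Constants $c$ depend only on $d$ and on the exponents. Constants $C$ may also depend on $\om$ and on other fixed parameters, but not on $t$ or $n$.

We use the Sobolev and Poincar\'e inequalities
\begin{equation}\label{eq:sob}
\|f\|_{d/(d-1)}\le c\|\nabla f\|_1,\qquad
\sum_{x\in B}|f(x)-(f)_B|\le cL\sum_{e\subset B}|\nabla f(e)| .
\end{equation}
In the first, $f$ vanishes at infinity. In the second, $B$ is a cube of side $L$ and $(f)_B$ is the mean of $f$ on $B$.

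We also use the martingale central limit theorem in two forms. Let $M^n$ be square integrable martingales in $\bbR^d$ started at $0$. They converge in law to a Brownian motion with covariance matrix $S$ if either of the following holds, with limits in probability for each $t$ and $\ve>0$.
\begin{itemize}
\item[(M1)] The jumps of $M^n$ are bounded by $1/n$, and $[M^n]_t\to tS$ \cite[Theorem~7.1.4]{EK86}.
\item[(M2)] $\langle M^n\rangle_t\to tS$, and the compensator of $\sum_{s\le t}|\Delta M^n_s|^2\ind_{\{|\Delta M^n_s|>\ve\}}$ tends to $0$ (\cite[Theorem~5.1]{He82} and the Cram\'er--Wold device).
\end{itemize}
A sequence of processes is called \emph{C-tight} if it is tight in the Skorohod space and all its limit points are continuous.

The walk killed on leaving a finite box has a symmetric generator, so its transition matrices have column sums at most one. Letting the box grow, we get
\begin{equation}\label{eq:col}
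\sum_xp^\om(s,x;t,y)\le1 .
\end{equation}

\begin{lemma}[Ergodic theorems]\label{lem:erg}
Let $f\in L^1(\prob)$. For $\prob$-a.e.\ $\om$ the following hold.
\begin{enumerate}[(i)]
\item $\frac1t\int_0^tf(\tau_{s,X_s}\om)\md s\to\mean[f]$ as $t\to\infty$, $\Prob$-a.s.
\item $\frac1t\int_0^t\sum_xu_s(x)f(\tau_{s,x}\om)\md s\to\mean[f]$ as $t\to\infty$.
\item For all compactly supported Riemann integrable $\varphi$ on $\bbR\times\bbR^d$,
\[
n^{-d-2}\int\sum_x\varphi(t/n^2,x/n)f(\tau_{t,x}\om)\md t\underset{n\to\infty}{\longrightarrow}\mean[f]\int\varphi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $f\ge0$. The Markov process $(\tau_{t,X_t}\om)_{t\ge0}$ has the semigroup $\cP_tf(\om)=\sum_xu_t(x)f(\tau_{t,x}\om)$. By stationarity and \eqref{eq:col},
\[
\mean[\cP_tf]=\mean\Big[f\sum_xp^\om(-t,-x;0,0)\Big]\le\mean[f].
\]
Applying this to $\ind_A$ and $1-\ind_A$ shows that $\prob$ is invariant. If $\cP_t\ind_A=\ind_A$ a.s.\ for all $t>0$, then $u_t>0$ forces $\ind_A\circ\tau_{t,x}=\ind_A$ a.s.\ for all $(t,x)$, so $A$ is trivial. Hence the process is stationary and ergodic. Birkhoff's theorem gives (i), and also convergence in $L^1(\prob)$ in (ii).

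By the Hopf--Dunford--Schwartz theorem \cite[Chapter~1]{Kr85}, if $T$ is a positive contraction of both $L^1$ and $L^\infty$, then $N^{-1}\sum_{j<N}T^jg$ converges a.s.\ for every $g\in L^1$. Taking $T=\cP_1$ and $g=\int_0^1\cP_sf\md s$ gives (ii) along the integers, and then for real $t$ since $f\ge0$.

For indicators of boxes with a corner at the origin, (iii) is Tempelman's ergodic theorem \cite[Chapter~6]{Kr85}; compare \cite[Proposition~4.1]{ACS21}. The general case follows by squeezing $\varphi$ between linear combinations of such indicators with rational corners.
\end{proof}

Define
\[
m(t):=\sum_x\mu_t(x)u_t(x),\qquad v_q(t):=\sum_x\nu_t(x)^qu_t(x).
\]
From now on we fix a typical $\om$. By Lemma~\ref{lem:erg}-(ii),
\begin{equation}\label{eq:avg}
\int_0^t\big(m(s)+v_1(s)\big)\md s\le Ct,\qquad t\ge1 .
\end{equation}
The expected number of jumps during $[s,t]$ is $\int_s^tm$. Counting the jumps into and out of $x$ gives the forward equation $u_t(x)=\ind_{\{0\}}(x)+\int_0^t\cL^\om_su_s(x)\md s$. Since $\sum_e\om_t(e)|\nabla u_t(e)|\le m(t)$ is locally integrable, we may sum by parts and use Fubini's theorem. Thus, for $F\in C^1([0,1])$ with $F(0)=0$,
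\begin{equation}\label{eq:diss}
\sum_xF(u_s(x))-\sum_xF(u_t(x))=\int_s^t\cE_\sigma\big(u_\sigma,F'(u_\sigma)\big)\md\sigma .
\end{equation}

\subsection{Decay of the heat kernel}

\begin{prop}\label{prop:nash}
Let $q\in[1,\infty)$ and $r\in(1,\infty)$ satisfy $r(d-2q)\le d$. For all $t>0$,
\[
\|u_t\|_r\le c\,t^{-\frac d2(1-\frac1r)}\Big(\frac1t\int_0^tv_q(s)\md s\Big)^{\frac d{2q}(1-\frac1r)} .
\]
\end{prop}

\begin{proof}
Let $S(t):=\|u_t\|_r^r$. By \eqref{eq:diss}, $-S'=r\,\cE_t(u_t,u_t^{r-1})$ a.e. Set
\[
\kappa:=\frac{r+1/q}{1-2/d+1/q},\qquad\beta:=\kappa\Big(1-\frac1d\Big),\qquad\gamma:=\kappa\Big(1-\frac1q\Big)+\frac1q .
\]
Then $2\beta=r+\gamma$, and the assumption on $r$ says that $\kappa\ge r$. For $a\ge b\ge0$, the Cauchy--Schwarz inequality gives
\[
(a^\beta-b^\beta)^2\le\beta^2\int_b^as^{r-2}\md s\int_b^as^\gamma\md s\le\frac{\beta^2}{r-1}(a^{r-1}-b^{r-1})(a-b)\,a^\gamma .
\]
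Combining this with \eqref{eq:sob} and the inequalities of Cauchy--Schwarz and H\"older,
\[
\|u_t\|_\kappa^{2\beta}\le c\|\nabla u_t^\beta\|_1^2\le c\,(-S')\sum_x\nu_t(x)u_t(x)^\gamma\le c\,(-S')\,v_q^{1/q}\,\|u_t\|_\kappa^{\gamma-1/q}.
\]
Therefore $\|u_t\|_\kappa^{r+1/q}\le c(-S')v_q^{1/q}$. As $u_t$ is a probability measure, Jensen's inequality yields $\|u_t\|_\kappa^\kappa\ge S^{(\kappa-1)/(r-1)}$. Since $(r+1/q)(1-1/\kappa)=r-1+2/d$, we arrive at
\[
-S'\ge c\,v_q^{-1/q}S^{1+\frac2{d(r-1)}} .
\]
Integrating, and using Jensen's inequality in time,
\[
S(t)^{-\frac2{d(r-1)}}\ge c\int_0^tv_q^{-1/q}\ge c\,t\Big(\frac1t\int_0^tv_q\Big)^{-1/q}. \qedhere
\]
\end{proof}

In particular, by \eqref{eq:avg},
\begin{equation}\label{eq:decay}
\|u_t\|_{d/(d-1)}\le Ct^{-1/2},\qquad t\ge1 .
\end{equation}

\subsection{Entropy and displacement}
Let $H(t):=-\sum_xu_t(x)\log u_t(x)$ and $I(t):=\cE_t(u_t,\log u_t)$. Jensen's inequality gives $H(t)\ge-d\log\|u_t\|_{d/(d-1)}$. For an upper bound, use that the relative entropy of $u_t$ with respect to the probability measure proportional to $\me^{-|x|/\lambda}$ is non-negative, with $\lambda=1+\Mean|X_t|$. This $\lambda$ is finite by \eqref{eq:avg}. We obtain
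\begin{equation}\label{eq:H}
\frac d2\log t-C\le H(t)\le d\log\big(1+\Mean|X_t|\big)+c,\qquad t\ge1 .
\end{equation}
Apply \eqref{eq:diss} to $F_\ve(a)=(a+\ve)\log(a+\ve)-\ve\log\ve$ and let $\ve\downarrow0$. On the right we have monotone convergence. On the left we have dominated convergence, because $0\le F_\ve(a)-a\log a\le a+a\log(1+1/a)$ for $\ve\le1$. Hence
\begin{equation}\label{eq:HI}
H(t)-H(s)=\int_s^tI(\sigma)\md\sigma .
\end{equation}
For $a,b>0$, both $2(a-b)^2/(a+b)$ and $4(\sqrt a-\sqrt b)^2$ are at most $(a-b)\log(a/b)$. With the Cauchy--Schwarz inequality this gives
\begin{equation}\label{eq:fisher}
\sum_e\om_t(e)|\nabla u_t(e)|\le\sqrt{I(t)m(t)},\quad
\|\nabla u_t\|_1\le\sqrt{I(t)v_1(t)},\quad
\cE_t(\sqrt{u_t})\le I(t).
\end{equation}

For $z\in\cN$ let $w_t(z):=\om_t(X_t,X_t+z)$ and $\rho_t(z):=u_t(X_t+z)/u_t(X_t)$. Then $\Mean\sum_zw_t(z)=\Mean\sum_zw_t(z)\rho_t(z)=m(t)$. We decompose
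\begin{equation}\label{eq:LZ}
2X_t=M_t+\widehat M_t+Z_t,\qquad Z_t:=\int_0^t\sum_zz\,w_s(z)\big(1-\rho_s(z)\big)\md s,
\end{equation}
where
\[
M_t:=X_t-\int_0^t\sum_zz\,w_s(z)\md s,\qquad
\widehat M_t:=X_t+\int_0^t\sum_zz\,w_s(z)\rho_s(z)\md s .
\]
The process $M$ is a martingale.

\begin{lemma}\label{lem:back}
For every $T>0$, the right-continuous version of $(\widehat M_T-\widehat M_{T-t})_{0\le t\le T}$ is a martingale.
\end{lemma}

\begin{proof}
The increments of $\widehat M$ after time $t$ are measurable with respect to $\mathcal G_t:=\sigma(X_r:r\ge t)$. Let $s<t$, let $Y$ be bounded and $\mathcal G_t$-measurable, and put $h_r(x):=\Mean^\om_{r,x}[Y]$ for $r\le t$. Applying the Markov property at the jump times and compensating the jumps,
\begin{align*}
\Mean\big[Y(X_t-X_s)\big]
&=\int_s^t\sum_{x,z}z\,u_r(x)\,\om_r(x,x+z)\,h_r(x+z)\md r\\
&=-\int_s^t\sum_{y,z}z\,u_r(y+z)\,\om_r(y,y+z)\,h_r(y)\md r .
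\end{align*}
The last expression is $-\Mean[Y\int_s^t\sum_zz\,w_r(z)\rho_r(z)\md r]$. So $\Mean[Y(\widehat M_t-\widehat M_s)]=0$.
\end{proof}

Both $M$ and $\widehat M$ have finite variation and the same jumps as $X$. Their quadratic variation matrices are therefore diagonal, and the $i$-th entry is the number $N^i_t$ of jumps in the directions $\pm e_i$.

\begin{prop}\label{prop:disp}
For $t\ge1$ we have $\Mean\sup_{s\le t}|X_s|\le C\sqrt t$ and $|H(t)-\frac d2\log t|\le C$.
\end{prop}

\begin{proof}
Let $T\ge1$. By Doob's inequality and \eqref{eq:avg}, the oscillations of $M$ and $\widehat M$ on $[T,2T]$ have expectation at most $C\sqrt T$. By \eqref{eq:HI} and \eqref{eq:fisher}, the expected variation of $Z$ on $[T,2T]$ is at most
\[
2\int_T^{2T}\sum_e\om_t(e)|\nabla u_t(e)|\md t\le C\sqrt T\,\big(H(2T)-H(T)\big)^{1/2}.
\]
Put $a_j:=2^{-j/2}\Mean\sup_{s\le2^j}|X_s|$, which is finite by \eqref{eq:avg}. By \eqref{eq:H}, $H(2^{j+1})-H(2^j)\le C+d\log(1+a_{j+1})$. Hence \eqref{eq:LZ} gives
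\[
a_{j+1}\le\frac{a_j}{\sqrt2}+C\sqrt{1+\log(1+a_{j+1})}\le\frac{a_j}{\sqrt2}+\frac{a_{j+1}}{10}+C .
\]
So $(a_j)$ is bounded, which is the first claim. The second follows from \eqref{eq:H}.
\end{proof}

\begin{prop}\label{prop:tight}
The sequence $X^{(n)}$ is C-tight under $\Prob$.
\end{prop}

\begin{proof}
Fix $0<\ve<T$. By Proposition~\ref{prop:disp}, $\limsup_n\Mean\sup_{t\le\ve}|X^{(n)}_t|\le C\sqrt\ve$ with $C$ independent of $\ve$. It therefore suffices to control the modulus of continuity on $[\ve,T]$ of the three rescaled terms in \eqref{eq:LZ}.

The compensator of $N^i_t$, divided by $t$, converges to $2\mean[\om_0(0,e_i)]$ by Lemma~\ref{lem:erg}-(i). The compensated process has variance at most $Ct$, so $N^i_t/t$ has the same limit in probability. By (M1), both $n^{-1}M_{n^2t}$ and the rescaled martingale of Lemma~\ref{lem:back}, reversed from time $n^2T$, converge to Brownian motions. Time reversal preserves the modulus of continuity, so this settles $M$ and $\widehat M$.

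For $Z$, let $G_n:=\int_{\ve n^2}^{Tn^2}\sum_zw_s(z)(1-\sqrt{\rho_s(z)})^2\md s$. By \eqref{eq:HI}, \eqref{eq:fisher} and Proposition~\ref{prop:disp}, for large $n$,
\[
\Mean[G_n]=2\int_{\ve n^2}^{Tn^2}\cE_s(\sqrt{u_s})\md s\le2\big(H(Tn^2)-H(\ve n^2)\big)\le C .
\]
Since $|1-\rho|\le(1-\sqrt\rho)^2+2|1-\sqrt\rho|$, we get for $\ve\le s\le t\le T$
\[
\frac{|Z_{n^2t}-Z_{n^2s}|}n\le\frac{G_n}n+2\sqrt{G_n}\Big(\frac1{n^2}\int_{n^2s}^{n^2t}\mu_\sigma(X_\sigma)\md\sigma\Big)^{1/2}.
\]
By Lemma~\ref{lem:erg}-(i), the last bracket converges $\Prob$-a.s.\ to $(t-s)\mean[\mu_0(0)]$, uniformly in $s$ and $t$. This completes the proof.
\end{proof}

\section{The invariance principle}\label{sec:ip}

\subsection{Harmonic coordinates}
As in \cite{ACDS18}, we obtain harmonic coordinates as weak limits of solutions of regularised equations. We give the proof because only first moments are available. Write $\Av_n$ for the average over $[0,n^2]\times B_n$, where $B_n:=[-n,n]^d\cap\bbZ^d$.

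\begin{prop}\label{prop:corr}
There is $g\colon\Omega\times\cN\to\bbR^d$ with $\mean[\om_0(0,z)|g(\om,z)|^2]<\infty$ and $\mean[g(\om,z)]=z$ such that the following holds. For $\prob$-a.e.\ $\om$ there is $\Phi\colon[0,\infty)\times\bbZ^d\to\bbR^d$, locally absolutely continuous in time, with $\Phi(0,0)=0$ and
\begin{equation}\label{eq:harm}
\Phi(t,x+z)-\Phi(t,x)=g(\tau_{t,x}\om,z),\qquad\partial_t\Phi+\cL^\om_t\Phi=0
\end{equation}
for a.e.\ $t$ and all $x,z$. Moreover, $\chi(t,x):=\Phi(t,x)-x$ satisfies $\Av_n|\chi|=o(n)$.
\end{prop}

\begin{proof}
We construct the $j$-th coordinate and omit the index $j$ from $g$, $\Phi$ and $\chi$.

\textsc{Step 1: Construction.} Let $a(z):=\om_0(0,z)$, $a_N:=a\wedge N$ and $D_zf:=f\circ\tau_{0,z}-f$. The operator $L_N:=\sum_za_N(z)D_z$ is bounded, symmetric and non-positive on $L^2(\prob)$. The time shifts form a strongly continuous unitary group, whose generator $D_0$ is skew-adjoint. Hence $N^{-1}-D_0-L_N$ is invertible, and there is $\phi_N$ in the domain of $D_0$ such that
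\[
D_0\phi_N=N^{-1}\phi_N-\sum_za_N(z)g_N(z),\qquad g_N(z):=z_j+D_z\phi_N .
\]
Multiplying by $\phi_N$ and summing by parts,
\[
N^{-1}\mean[\phi_N^2]+\frac12\sum_z\mean\big[a_N(z)g_N(z)^2\big]=\frac12\sum_z\mean\big[a_N(z)g_N(z)z_j\big].
\]
By Young's inequality and $\mean[a(z)]<\infty$, the left-hand side is bounded in $N$. Thus $N^{-1}\phi_N\to0$ in $L^2$. Along a subsequence, $\sqrt{a_N}\,g_N$ converges weakly in $L^2$ to a limit, which we write as $\sqrt a\,g$. By Assumption~\ref{ass:P}-(iii), $a_N^{\pm1/2}\to a^{\pm1/2}$ in $L^2$. Hence $g_N\to g$ and $a_Ng_N\to ag$ weakly in $L^1$. In particular $\mean[g(z)]=z_j$.

The difference $\phi_N\circ\tau_{0,x}-\phi_N$ is a finite sum of shifts of the $g_N(z)-z_j$. It therefore has a weak limit $\chi(0,x)$ in $L^1$. Define
\[
\chi(t,x):=\chi(0,x)-\int_0^t\sum_z(ag)(\tau_{s,x}\om,z)\md s .
\]
Since $\phi_N\circ\tau_{t,x}-\phi_N\circ\tau_{0,x}=\int_0^t(D_0\phi_N)\circ\tau_{s,x}\md s$, the variable $\chi(t,x)$ is the weak limit of $\phi_N\circ\tau_{t,x}-\phi_N$. So for each $t$ the first identity in \eqref{eq:harm} holds a.s., with $\Phi=x_j+\chi$. By Fubini's theorem it holds a.s.\ for a.e.\ $t$. The second identity now follows from the definition of $\chi$.

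\textsc{Step 2: Sublinearity on average.} Let $\eta(y):=\prod_i(1-|y_i|)_+$, so that $\sum_x\eta(x/n)=n^d$, and put $\bar\chi_n(t):=n^{-d}\sum_x\eta(x/n)\chi(t,x)$. Given $\ve>0$, Mazur's lemma provides a convex combination $\phi$ of the $\phi_N$ with $\sum_z\mean|g(z)-z_j-D_z\phi|\le\ve$. Apply the Poincar\'e inequality on $B_n$ to $\chi(t,x)-\phi(\tau_{t,x}\om)$, and then Lemma~\ref{lem:erg}-(iii). This gives $\limsup_nn^{-1}\Av_n|\chi-\bar\chi_n|\le c\ve$. Hence $\Av_n|\chi-\bar\chi_n|=o(n)$.

Next, by \eqref{eq:harm} and summation by parts, for $\theta\in[0,1]$,
\[
\frac{\bar\chi_n(\theta n^2)-\bar\chi_n(0)}n=n^{-d-2}\sum_{i=1}^d\int_0^{\theta n^2}\sum_x\partial_i\eta(x/n)\,(ag)(\tau_{s,x}\om,e_i)\md s,
\]
where $\partial_i\eta$ is the right derivative. As $\int\partial_i\eta=0$, Lemma~\ref{lem:erg}-(iii) shows that this tends to $0$, boundedly in $\theta$. With $b_n:=\bar\chi_n(0)$ we conclude that $\Av_n|\chi-b_n|=o(n)$. Comparing the scales $n$ and $2n$ gives $|b_{2n}-b_n|=o(n)$, and so $b_{2^l}=o(2^l)$. Thus $\Av_n|\chi|=o(n)$ along powers of two, and hence along all integers.
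\end{proof}

\subsection{Proof of Theorem~\ref{thm:ip}}
Let $W_t:=\Phi(t,X_t)$ and $\Gamma(\om):=\sum_z\om_0(0,z)\,g(\om,z)\otimes g(\om,z)$. By \eqref{eq:harm}, $W$ is a local martingale with $\langle W\rangle_t=\int_0^t\Gamma(\tau_{s,X_s}\om)\md s$. It is square integrable by Lemma~\ref{lem:erg}-(ii). By Lemma~\ref{lem:erg}-(i), $\langle W\rangle_t/t\to\Sigma^2:=\mean[\Gamma]$. The same lemma, applied to $\sum_z\om_0(0,z)|g(\om,z)|^2\ind_{\{|g(\om,z)|>L\}}$ with $L\to\infty$, gives the second condition in (M2). Hence $W^{(n)}_t:=n^{-1}W_{n^2t}$ converges to a Brownian motion with covariance $\Sigma^2$. This matrix is non-degenerate, since for $\xi\in\bbR^d$
\[
\xi_i^2=\mean[\xi\cdot g(\om,e_i)]^2\le\mean\big[\om_0(0,e_i)^{-1}\big]\;\xi\cdot\Sigma^2\xi .
\]

It remains to show that $Y^{(n)}_t:=W^{(n)}_t-X^{(n)}_t=n^{-1}\chi(n^2t,X_{n^2t})$ tends to zero. For $0<\ve<T$ and $K\in\mathbb N$, H\"older's inequality and \eqref{eq:decay} give
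\[
\Mean\int_\ve^T\big(1\wedge|Y^{(n)}_t|\big)\ind_{\{|X^{(n)}_t|\le K\}}\md t\le C\Big(n^{-d-3}\int_0^{Tn^2}\sum_{x\in B_{Kn}}|\chi(s,x)|\md s\Big)^{1/d}.
\]
The right-hand side tends to $0$ by Proposition~\ref{prop:corr}. Letting $K\to\infty$ with the help of Proposition~\ref{prop:disp}, and then $\ve\to0$, we get $\Mean\int_0^T(1\wedge|Y^{(n)}_t|)\md t\to0$. By Proposition~\ref{prop:tight}, $Y^{(n)}$ is C-tight. Every limit point is thus continuous and vanishes for a.e.\ $t$. Hence $Y^{(n)}\to0$ locally uniformly in probability. \qed

\section{Local limit theorems}\label{sec:lclt}

\subsection{Convergence in $\ell^r$}

\begin{proof}[Proof of Theorem~\ref{thm:lr}]
Since the limit is continuous, Theorem~\ref{thm:ip} also holds as $n\to\infty$ through the reals. Fix $\de\in(0,1/2)$.

\textsc{Step 1: Good times.} By \eqref{eq:avg}, \eqref{eq:HI}, \eqref{eq:fisher} and Proposition~\ref{prop:disp}, $\int_{t/2}^t\|\nabla u_s\|_1\md s\le C\sqrt t$ for $t\ge2$. So there is $s=s(t)\in[(1-\de)t,t]$ with $\|\nabla u_s\|_1\le C/(\de\sqrt t)$. For $\alpha>0$, partition $\bbZ^d$ into cubes of side $\lceil\alpha\sqrt s\rceil$, and let $\Pi$ be the operator that averages over each cube. By the Poincar\'e inequality, for large $t$,
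\[
\|u_s-\Pi u_s\|_1+\|k_s-\Pi k_s\|_1\le C\alpha/\de .
\]
Moreover, $\|\Pi u_s-\Pi k_s\|_1\to0$ by Theorem~\ref{thm:ip} and Scheff\'e's lemma. As $\alpha$ is arbitrary, $\|u_{s(t)}-k_{s(t)}\|_1\to0$.

\textsc{Step 2: All times.} Let $\ve:=\de^{1/3}$, and let $k^*_t(y)$ be the supremum of $k_\sigma(x)$ over $\sigma\in[(1-\de)t,t]$ and $|x-y|\le\ve\sqrt t$. By the Markov property at time $s=s(t)$ and \eqref{eq:col},
\[
u_t(y)\le k^*_t(y)+\sum_x|u_s(x)-k_s(x)|\,p^\om(s,x;t,y)+\Prob\big[X_t=y,\ |X_t-X_s|>\ve\sqrt t\big].
\]
Therefore
\[
\|(u_t-k_t)_+\|_1\le\|k^*_t-k_t\|_1+\|u_s-k_s\|_1+\Prob\big[|X_t-X_s|>\ve\sqrt t\big].
\]
By Step~1 and Theorem~\ref{thm:ip}, the upper limit of the right-hand side is at most $C(\ve+\de+\de/\ve^2)$, with $C$ depending only on $\Sigma^2$. Let $\de\to0$. Since $\|u_t\|_1=1$ and $\|k_t\|_1\to1$, this proves \eqref{eq:tv}.

For \eqref{eq:lr}, choose a finite $r'>r$ with $r'(d-2q)\le d$. By Proposition~\ref{prop:nash} and Lemma~\ref{lem:erg}-(ii), $\|u_t-k_t\|_{r'}\le Ct^{-\frac d2(1-\frac1{r'})}$ for $t\ge1$. Interpolating between this bound and \eqref{eq:tv} gives the claim.
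\end{proof}

\subsection{Uniform convergence on the critical line}
Decreasing $p$ and $q$ only weakens the integrability assumptions of Theorem~\ref{thm:unif}-(i). We may therefore assume that $(d+2)/p+d/q=2$. Then $q\ge d/2$, and $p_*:=p/(p-1)$ satisfies
\begin{equation}\label{eq:line}
p_*\Big(1+\frac1q\Big)=\frac{d+2}d .
\end{equation}
Equip $\bbR\times\bbZ^d$ with $n^{-d-2}$ times the product of Lebesgue and counting measure. We write $|A|$ for the measure of $A$, and $\|\cdot\|_{\alpha,A}$ for the $L^\alpha$-norm on $A$.

\begin{lemma}\label{lem:sob}
Let $f\ge0$ be bounded, with bounded support, and vanish outside $A\subset\bbR\times\bbZ^d$. Put $\cM:=\sup_tn^{-d}\|f_t\|_2^2$ and $\cD:=n^{-d}\int\cE_t(f_t)\md t$. Then
\[
\|f^2\|_{p_*,A}\le c\,\|\nu\|_{q,A}^{d/(d+2)}\,(\cM+\cD).
\]
\end{lemma}

\begin{proof}
Let $\beta:=2p_*-2/d\ge1$. By \eqref{eq:line}, $2\beta-2=2p_*(1-1/q)$. By H\"older's inequality, \eqref{eq:sob} and the bound $|a^\beta-b^\beta|\le\beta|a-b|(a\vee b)^{\beta-1}$,
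\[
\sum_xf_t^{2p_*}\le c\|f_t\|_2^{2/d}\|\nabla f_t^\beta\|_1\le c\|f_t\|_2^{2/d}\,\cE_t(f_t)^{1/2}\Big(\sum_{x:f_t(x)>0}\nu_tf_t^{2\beta-2}\Big)^{1/2}.
\]
Integrate in time and apply H\"older's inequality again. With $G:=\|f^2\|_{p_*,A}^{p_*}$ this gives
\[
G\le c\,\cM^{1/d}\,\cD^{1/2}\,\|\nu\|_{q,A}^{1/2}\,G^{(1-1/q)/2}.
\]
The claim follows from \eqref{eq:line}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unif}-(i)]
Fix $t_0>0$, $x_0\in\bbR^d$ and $\ve>0$. Choose $\varrho\in(0,t_0/2)$ such that $|k_t(x)-k_{t_0}(x_0)|\le\ve$ whenever $|t-t_0|\vee|x-x_0|_\infty\le\varrho$. Let
\[
Q(\sigma):=\big\{(t,x)\in\bbR\times\bbZ^d:|t/n^2-t_0|\vee|x/n-x_0|_\infty\le\sigma\big\},
\]
and let $h$ be either of the two functions $\pm(n^du_t(x)-k_{t_0}(x_0))$. By compactness it suffices to show that
\begin{equation}\label{eq:goal}
\limsup_{n\to\infty}\sup_{Q(\varrho/2)}h\le2\ve .
\end{equation}
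Let $\de_j$, $j\ge1$, be proportional to $j^{-9/8}$ with $\sum_j\de_j=\varrho/2$. Define
\[
Q_j:=Q(\varrho-\de_1-\dots-\de_j),\qquad h_j:=\big(h-\ve(2-2^{-j})\big)_+,\qquad Y_j:=\|h_j^2\|_{p_*,Q_j},
\]
and $A_j:=Q_{j-1}\cap\{h_j>0\}$. On $Q_0$ we have $h_0\le n^d|u_t(x)-k_t(x)|$. Since $q\ge d/2$, Theorem~\ref{thm:lr} applies with $r=2p_*$, and so $Y_0\to0$ as $n\to\infty$.

\textsc{Step 1: One-step estimate.} Let $1\le j\le J:=\lceil d\log_2n\rceil$. For large $n$ we have $\de_jn\ge4$. Choose a spatial cut-off $\eta$ that equals $1$ on the cube of $Q_j$, vanishes on the boundary of and outside the cube of $Q_{j-1}$, and satisfies $|\nabla\eta|\le c/(\de_jn)$. Let $\zeta(t)$ increase linearly from $0$ at the initial time of $Q_{j-1}$ to $1$ at the initial time of $Q_j$, and equal $1$ afterwards. Put $f:=\zeta\eta h_j\ind_{Q_{j-1}}$.

The function $h_j$ satisfies $\partial_th_j\le\cL^\om_th_j$. Test this inequality with $\zeta^2\eta^2h_j$, and use on each edge the identity
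\[
(a-b)(\alpha^2a-\beta^2b)=(\alpha a-\beta b)^2-ab(\alpha-\beta)^2 .
\]
With $\cM$ and $\cD$ as in Lemma~\ref{lem:sob}, we get
\begin{equation}\label{eq:energy}
\cM+\cD\le C\de_j^{-2}\|(1+\mu)h_j^2\|_{1,Q_{j-1}}\le Cj^{9/4}\|1+\mu\|_{p,A_j}Y_{j-1}.
\end{equation}
If $p<\infty$, then $\|(1+\mu)\log^5(\me+\mu)\|_{p,Q_0}\le C$ by Lemma~\ref{lem:erg}-(iii). Splitting according to whether $1+\mu$ exceeds $|A|^{-1/(2p)}$, we find
\[
\|1+\mu\|_{p,A}\le C\log^{-5}(1/|A|)\qquad\text{for }A\subset Q_0\text{ with }|A|\le1/2 .
\]
If $p=\infty$, this norm is bounded. The same statements hold for $\nu$ and $q$. At least one of $p$ and $q$ is finite, and $5d/(d+2)\ge5/2$. Hence Lemma~\ref{lem:sob} and \eqref{eq:energy} give
\begin{equation}\label{eq:step}
Y_j\le Cj^{9/4}\log^{-5/2}(1/|A_j|)\,Y_{j-1}\qquad\text{if }|A_j|\le1/2,
\end{equation}
with $C$ independent of $j$ and $n$.

\textsc{Step 2: Iteration.} Let $L\ge1$ and $y:=\ve^2\me^{-L}/16$. For large $n$ we have $Y_0\le y$. Suppose that $Y_{j-1}\le16^{1-j}y$. Since $h_{j-1}\ge\ve2^{-j}$ on $A_j$,
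\[
|A_j|\le\big(4^j\ve^{-2}Y_{j-1}\big)^{p_*}\le\me^{-j-L}.
\]
By \eqref{eq:step}, $Y_j\le CL^{-1/4}Y_{j-1}$, and we fix $L$ so large that $CL^{-1/4}\le1/16$. By induction, $Y_j\le16^{-j}y$ for all $j\le J$. Finally, \eqref{eq:energy} with $j=J$ gives
\[
\sup_{Q_J}h_J^2\le n^d\cM\le Cn^dJ^{9/4}16^{-J}\longrightarrow0 .
\]
This proves \eqref{eq:goal}.
\end{proof}

\section{Optimality of the moment condition}\label{sec:opt}
We now prove Theorem~\ref{thm:unif}-(ii). Increasing $p$ and $q$ strengthens $M(p,q)$, so we may assume that $(d+2)/p+d/q=2$. In particular $p\ge2$.

\subsection{Transport along a tube}
A \emph{tube} is given by numbers $T>0$ and $R\ge1$ and by smooth functions $\ell>0$, $A>0$ and $\xi$ on $[0,T]$, with $\dot\ell<0$. Put
\[
b:=-\ell\dot\ell,\qquad y=y(t,x):=\frac{x-\xi(t)e_1}{\ell(t)},\qquad
\cT:=\big\{(t,x)\in[0,T]\times\bbR^d:|y|_\infty\le R+2\big\}.
\]
On $\cT$ define $a_i(t,x):=b(t)$ if $|y_i|=|y|_\infty$, and $a_i(t,x):=A(t)$ otherwise. So the conductivity is $A$ along the surfaces of the cubes centred at $\xi(t)e_1$, and $b$ across them. The \emph{action} of the tube is
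\[
\cA:=\me^{-R^2/4}\log\frac{\ell(0)}{\ell(T)}+\int_0^T\frac{\dot\ell^2+\dot\xi^2}A\md t .
\]
Let $\cT_n:=\{(t,x)\in\bbR\times\bbZ^d:(t/n^2,x/n)\in\cT\}$. We say that $\om$ \emph{contains the tube at scale $n$} if
\begin{equation}\label{eq:contains}
\om_t(x,x+e_i)=a_i(t/n^2,x/n)\qquad\text{for all }(t,x)\in\cT_n\text{ and all }i .
\end{equation}

\begin{lemma}\label{lem:tube}
For every tube with $\cA\le1$ there is $n_0$ with the following property. Let $\om$ contain the tube at a scale $n\ge n_0$, and let $h$ satisfy $\partial_th=\cL^\om_th$ and $|h|\le1$ on $\cT_n$. Then
\[
\min_{x:(0,x)\in\cT_n}h(0,x)-\max_{x:(n^2T,x)\in\cT_n}h(n^2T,x)\le c\sqrt\cA,
\]
where $c$ depends only on $d$.
\end{lemma}

\begin{proof}
\textsc{Step 1: A travelling bump.} Let $\zeta(r):=1\wedge(R+1-r)_+$ and $\Theta(r):=\lambda\zeta(r)^2\me^{-r^2/2}$. Here $\lambda\le c$ is chosen so that $\psi(y):=\Theta(|y|_\infty)$ is a probability density on $\bbR^d$. The vector field
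\[
V(y):=y_2\big(-\partial_2\psi(y),\,\partial_1\psi(y),\,0,\dots,0\big)
\]
satisfies $\dv V=\partial_1\psi$ in the sense of distributions. Hence
\[
U(t,x):=\ell^{-d}\psi(y),\qquad J(t,x):=\ell^{-d}\big(\dot\ell\,y\,\psi(y)+\dot\xi\,V(y)\big)
\]
satisfy $\partial_tU+\dv J=0$. Also $|J|^2+|\nabla U|^2\le CU$, where $C$ depends on the tube.

Let $F_i:=J_i-a_i\partial_iU$. Consider a point where $r=|y|_\infty$ is attained only by the coordinate $i$. There $\partial_j\psi=0$ for $j\ne i$, and consequently $V_i=0$. Since $b=-\ell\dot\ell$,
\[
|F_i|=\ell^{-d}|\dot\ell|\,|r\Theta+\Theta'|,\qquad
|F_j|\le\ell^{-d}r\big(|\dot\ell|\Theta+|\dot\xi||\Theta'|\big)\quad\text{for }j\ne i .
\]
The function $(r\Theta+\Theta')^2/\Theta=4\lambda(\zeta')^2\me^{-r^2/2}$ has $y$-integral at most $c\,\me^{-R^2/4}$. The function $r^2(\Theta+(\Theta')^2/\Theta)$ has $y$-integral at most $c$. As $\dot\ell^2/b=|\dot\ell|/\ell$, we obtain, with the convention $0/0=0$,
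\begin{equation}\label{eq:action}
\sum_i\int_0^T\!\!\int\frac{F_i^2}{a_iU}\md x\md t\le c\cA .
\end{equation}

Now convolve $U$ and $J$ in $x$ with a smooth probability density that is positive exactly on a small open cube centred at $0$. This preserves the continuity equation. By the Cauchy--Schwarz inequality it also preserves the bound $|J|^2+|\nabla U|^2\le CU$. The integrand in \eqref{eq:action} therefore stays bounded, and it converges a.e.\ as the cube shrinks. Doubling $c$, we may thus assume in addition that $U$ and $J$ are smooth in $x$ and supported in $\{|y|_\infty\le R+3/2\}$.

\textsc{Step 2: Discretisation.} For $e=\{x,x+e_i\}$ set
\begin{align*}
U^n_t(x)&:=n^{-d}U(t/n^2,x/n), & J^n_t(e)&:=n^{-d-1}J_i(t/n^2,x/n),\\
\widehat U^n_t(e)&:=U^n_t(x)+U^n_t(x+e_i), & F^n_t(e)&:=J^n_t(e)-\om_t(e)\nabla U^n_t(e).
\end{align*}
For large $n$ these functions, together with the neighbours of their supports, live in $\cT_n$. Consider
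\[
\cA_n:=\int_0^{n^2T}\sum_e\frac{F^n_t(e)^2}{\om_t(e)\widehat U^n_t(e)}\md t .
\]
Since $|J|^2\le CU$ and $\sqrt U$ is Lipschitz in $x$, the summands are $O(n^{-d-2})$. By dominated convergence, $\cA_n$ tends to half the left-hand side of \eqref{eq:action}.

By Taylor's formula, $\sum_xf\,\partial_tU^n=\sum_eJ^n\nabla f+O(n^{-3})$, uniformly over functions $f$ with $|f|\le1$ on $\cT_n$. Using the equation for $h$ and the identity $\cL^\om_t(h^2)(x)=2h\cL^\om_th(x)+\sum_{y\sim x}\om_t(x,y)(h(y)-h(x))^2$, we get
\begin{align*}
\partial_t\sum_xU^nh&=\sum_eF^n\nabla h+O(n^{-3}),\\
\partial_t\sum_xU^nh^2&=\sum_eF^n\nabla(h^2)-\sum_e\om\,\widehat U^n(\nabla h)^2+O(n^{-3}).
\end{align*}
Let $\cD_n:=\int_0^{n^2T}\sum_e\om\,\widehat U^n(\nabla h)^2\md t$. We have $\sum_xU^n_t(x)\to1$ and $|\nabla(h^2)|\le2|\nabla h|$. So the second identity gives $\cD_n\le1+2\sqrt{\cA_n\cD_n}+o(1)$, and hence $\cD_n\le c$. The first identity then shows that $\sum_xU^n_th_t$ changes by at most $\sqrt{\cA_n\cD_n}+o(1)$ between the times $0$ and $n^2T$. All error terms are uniform in $\om$ and $h$, and $\cA>0$, so the lemma follows.
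\end{proof}

\subsection{Tubes of small cost}
The \emph{cost} of a tube is
\[
\cC:=\int_0^T(R\ell)^d\big(1+A^p+b^{-q}\big)\md t .
\]
If $p=\infty$ we omit the term $A^p$ and require $A\le1$ instead. If $q=\infty$ we omit $b^{-q}$ and require $b\ge1$.

\begin{lemma}\label{lem:cheap}
There is a sequence of tubes with $b\le A$, $T\le1$ and $0=\xi(0)\le\xi\le1/2$ along which $\cA$, $\cC$ and $R\ell(0)$ tend to $0$, and along which
\[
(T,\xi(T))\longrightarrow(T_*,\xi_*):=\begin{cases}(0,1/2)&\text{if }p<\infty,\\(1,0)&\text{if }p=\infty.\end{cases}
\]
\end{lemma}

\begin{proof}
Let $N$ be large and $R:=\log N$. We parametrise time by $s\in[N,2N]$ through $\mathrm dt=\theta(s)\md s$, and take $\ell=\me^{-s}$. Then $b=\me^{-2s}/\theta$. The first term of $\cA$ equals $N\me^{-R^2/4}$, which tends to $0$, and $R\ell(0)\to0$.

If $p<\infty$, choose
\[
\theta:=N^{-2/3}\me^{-ds/(p-1)},\qquad A:=N^{-7/8}/\theta,\qquad\xi:=\frac{s-N}{2N}.
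\]
Then $b\le A$, $T\to0$ and $\xi(T)=1/2$. The second term of $\cA$ is
\[
N^{7/8}\int_N^{2N}\big(\me^{-2s}+(2N)^{-2}\big)\md s\longrightarrow0 .
\]
Since $p\ge2$,
\[
\int_0^T\ell^dA^p\md t=N^{-7p/8}\int_N^{2N}\me^{-ds}\theta^{1-p}\md s=N^{1/3-5p/24}\le N^{-1/12}.
\]
If $q<\infty$, the relation between $p$ and $q$ reads $d(1+q)/(p-1)=2q-d$. Hence
\[
\int_0^T\ell^db^{-q}\md t=\int_N^{2N}\me^{(2q-d)s}\theta^{1+q}\md s=N^{1-2(1+q)/3}\le N^{-1/3}.
\]
If $q=\infty$, then $d/(p-1)=2$ and $b=N^{2/3}\ge1$. In both cases $\cC\to0$.

If $p=\infty$, then $q=d/2$, and we choose $\theta:=1/N$, $A:=1$ and $\xi:=0$. Then $T=1$ and $b=N\me^{-2s}\le1$. The second term of $\cA$ is $N\int_N^{2N}\me^{-2s}\md s\to0$, and $\int_0^T\ell^db^{-q}\md t=N^{-q}$. Again $\cC\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unif}-(ii)}
We place the tubes periodically on widely separated scales, with independent random shifts. Hierarchical environments of this kind are also used in \cite{BBT16}.

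\textsc{Step 1: The environment.} From Lemma~\ref{lem:cheap} select a subsequence of tubes $\cT^j$, $j\ge1$, with $\cC_j\le2^{-j}$, $\cA_j\le1$ and $(R_j+2)\ell_j(0)\le1/8$. Choose primes $n_1<n_2<\dots$ such that $n_j\ell_j(T_j)\ge1$ and Lemma~\ref{lem:tube} applies to $\cT^j$ at scale $n_j$. One more growth condition is imposed in Step~2. Choose $P_j\in(n_j^2,2n_j^2)$ such that the numbers $1/P_j$ are linearly independent over $\mathbb Q$. Let
\[
\Omega:=\prod_{j\ge1}(\bbR/P_j\bbZ)\times(\bbZ^d/n_j\bbZ^d),
\]
let $\prob$ be the Haar measure, and let $\tau_{t,x}$ subtract $(t,x)$ from every coordinate. By the choice of $P_j$ and $n_j$, only the trivial character of $\Omega$ is invariant under all $\tau_{t,x}$. Hence the action is ergodic.

The \emph{tubes of level $j$} are the sets $(s,z)+\cT^j_{n_j}$, where $(s,z)\in\bbR\times\bbZ^d$ runs through the class given by the $j$-th coordinate of $\om$. They are pairwise disjoint. A given point lies in one of them with probability at most $c\,\cC_j$, so it a.s.\ lies in only finitely many tubes. Define $\om_t(x,x+e_i)$ by the translate of \eqref{eq:contains} for the tube of highest level containing $(t,x)$. If there is no such tube, set it equal to $1$.

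A period cell of level $j$ has volume at least $n_j^{d+2}$, and a cross-section of the tube has at most $c(R_j\ell_jn_j)^d$ sites. Since $b\le A$, for finite $p$ and $q$
\[
\mean[\om_0(e)^p]\le1+c\sum_j\cC_j<\infty,\qquad\mean[\om_0(e)^{-q}]\le1+c\sum_j\cC_j<\infty .
\]
If $p=\infty$ all conductances are at most $1$, and if $q=\infty$ they are at least $1$. Thus Assumption~\ref{ass:P} and $M(p,q)$ hold.

\textsc{Step 2: Tubes are seen infinitely often.} Let $D_j:=[0,3n_j^2]\times B_{n_j}$. For fixed $n_j$, consider the probability that a tube of level $j+1$ meets $D_j$. Its upper limit as $n_{j+1}\to\infty$ is at most the volume of the compact set $\cT^{j+1}$, which is at most $c\,2^{-j}$. We take $n_{j+1}$ so large that this probability is at most $2c\,2^{-j}$. The sets $D_j$ increase, so by the Borel--Cantelli lemma, a.s.\ for all large $j$ no tube of level greater than $j$ meets $D_j$.

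Let $\ve_j:=\frac18j^{-1/(d+1)}$. Let $E_j$ be the event that some tube of level $j$ has a base point $(s,z)$ with $|s/n_j^2-1|\le\ve_j$ and $|z|\le\ve_jn_j$. These events are independent and $\prob[E_j]\ge c/j$, so a.s.\ infinitely many of them occur. For such $j$, if $j$ is large, the tube in question lies in
\[
\big\{(t,x):n_j^2/2\le t\le3n_j^2,\ |x|\le n_j\big\}\subset D_j,
\]
and $\tau_{s,z}\om$ contains $\cT^j$ at scale $n_j$.

\textsc{Step 3: Conclusion.} Take $\om$ as in Step~2, and suppose that \eqref{eq:unif} holds with $K=1$ and $[T_1,T_2]=[\frac12,3]$. Let $j\to\infty$ along the indices found in Step~2. The function $h_j:=n_j^d\,p^\om(0,0;\cdot,\cdot)$ solves the heat equation, and on the tube it is bounded by a constant $M$ independent of $j$. By \eqref{eq:unif}, it converges uniformly to $k_1(0)$ on the initial cross-section of the tube, and to $k_{1+T_*}(\xi_*e_1)$ on the final one. Since $\cA_j\to0$, Lemma~\ref{lem:tube} applied to $h_j/M$ gives
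\[
k_1(0)\le k_{1+T_*}(\xi_*e_1).
\]
But $k_1(0)>k_1(e_1/2)$ and $k_1(0)>k_2(0)$. This contradiction completes the proof. \qed

\end{document}
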